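# The irrationality of the 5-adic zeta value $\zeta_5(5)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kubota–Leopoldt zeta value $\zeta_5(5)$ is irrational. The proof uses Hankel determinants built from the sum of the $5$-adic Hurwitz zeta functions at $x$ and $2x$. Up to rational terms, this sum equals the same multiple of $\zeta_5(5)$ at every $x$ of denominator $5$. The same estimates show that $1,\zeta_p(3,1/q),\zeta_p(5,1/q)$ are linearly independent over $\mathbb Q$ for every prime power $q=p^r\ge4$. For $q=p$, Kawashima and Poëls had obtained this when $p\ge89$.

*Key words and phrases*: $p$-adic zeta value, irrationality, linear independence, Hankel determinant.

*MSC 2020*: 11J72 (primary), 11J61 (secondary).

## 1. Introduction

After Apéry's theorem on $\zeta(3)$, no further individual odd zeta value was proved irrational until Fauzan [F] treated $\zeta(5)$ in 2026. His proof replaces small linear forms by small Hankel determinants, a point of view considered earlier by Zudilin [Z] and Brown [Br]. It has since been reworked and extended by Lai [L] and Davidson [D], among others.

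The list of known cases is also short for the $p$-adic values $\zeta_p(s)=L_p(s,\omega^{1-s})$. Calegari [Cal] proved that $\zeta_2(3)$ and $\zeta_3(3)$ are irrational, and Beukers [B] recovered this by Padé approximation. The value $\zeta_2(5)$ was settled by Calegari, Dimitrov and Tang [CDT], and again by Lai, Sprang and Zudilin [LSZ]. As reported in [L, §1], Kilani has obtained $\zeta_2(7)$ and $\zeta_3(5)$ by Fauzan's method. For $p\ge5$, Lai, Lupu and Sprang [LLS] proved that $\zeta_p(s)$ is irrational for some odd $s\le p+p/\log p+5$, without identifying $s$.

**Motivation.** Kawashima and Poëls [KP] prove that $1,\zeta_p(3,1/q),\zeta_p(5,1/q)$ are linearly independent when the power $q$ of $p$ is large enough. Their aim is to pass from Hurwitz values to the values $\zeta_p(s)$. In particular, they ask whether $1,\zeta_p(3),\zeta_p(5)$ are linearly independent for $p=2,3$. For these two primes, $\zeta_p(s)$ is a rational multiple of a single Hurwitz value. For $p\ge5$ it is a sum of several, and their individual irrationality says nothing about the sum.

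### 1.1. Main results

**Theorem 1.1.** *The $5$-adic number $\zeta_5(5)$ is irrational.*

**Theorem 1.2.** *Let $p$ be a prime, and let $x$ be a rational number with denominator $q=p^r\ge4$. Then*
$$1,\qquad \omega(x)^{-2}\zeta_p(3,x),\qquad \omega(x)^{-4}\zeta_p(5,x)$$
*are linearly independent over $\mathbb Q$.*

The Teichmüller factors are rational when $x=1/q$. The case $q=4$ covers the question of [KP] for $p=2$. Our estimates do not reach $q=3$, and we leave that question open for $p=3$.

**Remark 1.3.** The five pairs $(p,s)$ listed above all satisfy $s<12\log p/(p-1)$. In Calegari's modular construction, this inequality says that the $p$-adic radius of convergence exceeds the growth rate $e^s$ of the denominators. It fails for $(5,5)$, since $3\log5<4.83$.

We know of no published irrationality proof for an individual $\zeta_p(s)$ with $p\ge5$. We recall an unrefereed announcement by C. D. Long, based on holonomy bounds, of a longer list of values including $\zeta_5(5)$. We have not been able to check it, it is not recorded in [L], and we use nothing from it.

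**Strategy.** Assume that $\zeta_5(5)$ is rational.

- In Section 3 we construct a linear form taking rational values on rational functions with simple poles in $\frac15\mathbb Z\setminus\mathbb Z$, and a Hankel determinant $H$ of this form.
- In Section 4 we study $H$ at large primes and prove that it does not vanish.
- In Section 5 we estimate $H$ at every place.
- In Section 6 we contradict the product formula.

Section 7 proves Theorem 1.2 by a simpler version of the argument.

**Remark 1.4 (Comparison with earlier work).** The general scheme is Fauzan's, and our treatment of large primes parallels [D, Lemma 2.4]. Volkenborn integrals were brought into the subject by Sprang [S]. Auxiliary primes are used for non-vanishing in [LS] and [L], and combinations of dilated sums are used to eliminate zeta values in [FSZ].

Three features are specific to our construction. A dilation eliminates the quadratic character modulo $5$, which allows four poles in each unit interval. The weight has zeros of decreasing multiplicity at both integers and half-integers. Finally, we normalize $H$ by a discriminant, which reduces the sum over primes to a finite computation.

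## 2. Notation

The letter $\ell$ denotes a prime and $v_\ell$ its valuation. We write $u_\pm=\max(\pm u,0)$, $(t)_k=t(t+1)\cdots(t+k-1)$, and $\gamma$ for Euler's constant.

We use the Volkenborn integral [Co, Chapter 11]. It satisfies $\int_{\mathbb Z_p}t^j\,dt=B_j$ and, for locally analytic $g$,
$$\int g(t+1)\,dt=\int g(-t)\,dt=\int g(t)\,dt+g'(0),\qquad \int g(t)\,dt=p^{-m}\sum_{c=0}^{p^m-1}\int g(c+p^mt)\,dt. \tag{2.1}$$
For odd $s\ge3$ and $|a|_p\ge3$, put
$$J_s(a)=\int_{\mathbb Z_p}(t+a)^{1-s}\,dt=(s-1)\,\omega(a)^{1-s}\zeta_p(s,a).$$
By (2.1),
$$J_s(a+1)=J_s(a)-(s-1)a^{-s},\qquad J_s(1-a)=J_s(a). \tag{2.2}$$
For $p=5$, the definition of the Kubota–Leopoldt function gives $\zeta_5(5)=\frac15\sum_{j=1}^4\zeta_5(5,j/5)$. Hence
$$J_5(1/5)+J_5(2/5)=2\cdot5^5\,\zeta_5(5). \tag{2.3}$$

For a compactly supported signed measure $\nu$ on $\mathbb C$, put
$$U^\nu(z)=\int\log|z-z'|\,d\nu(z'),\qquad I(\nu)=\int U^\nu\,d\nu .$$
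If $\nu$ is a difference of two positive measures of equal mass and finite energy, then $I(\nu)\le0$ [ST, Lemma I.1.8].

## 3. Construction of the determinants

In Sections 3–6 we take $p=5$ and assume that
$$\xi:=16\cdot5^5\zeta_5(5)\in\mathbb Q .$$
Implied constants may depend on $\xi$. Put $\Lambda=\frac15\mathbb Z\setminus\mathbb Z$ and $\Sigma=\frac12\mathbb Z$. For $R\in\mathbb Q(t)$ whose poles are simple and lie in $\Lambda$, define
$$\varphi(R)=-\frac1{12}\int_{\mathbb Z_5}\big(16R'''(t)+R'''(t/2)\big)\,dt .$$
In particular,
$$\varphi(t^j)=-\tfrac1{12}\,j(j-1)(j-2)\,(16+2^{3-j})\,B_{j-3}. \tag{3.1}$$
For $\lambda\in\Lambda$, put $F(\lambda)=\varphi\big(1/(t-\lambda)\big)$. Let $\Sigma(\lambda)$ be $\Sigma\cap[0,\lambda)$ if $\lambda>0$, and $\Sigma\cap(\lambda,0)$ if $\lambda<0$. Let $\kappa(\sigma)$ be $33$ for integers $\sigma$, and $1$ otherwise.

**Lemma 3.1.** *For every $\lambda\in\Lambda$,*
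$$F(\lambda)=\xi-\sum_{\sigma\in\Sigma(\lambda)}\frac{\kappa(\sigma)}{|\sigma-\lambda|^5}.$$
*Thus $\varphi$ takes rational values, and $F$ is bounded for the usual absolute value.*

*Proof.* By definition, $F(\lambda)=8\big(J_5(-\lambda)+J_5(-2\lambda)\big)$. Move both arguments into $(0,1)$ by (2.2). The first move subtracts $32|\sigma-\lambda|^{-5}$ for each integer $\sigma\in\Sigma(\lambda)$. The second subtracts $|\sigma-\lambda|^{-5}$ for each $\sigma\in\Sigma(\lambda)$. One of $\lambda,2\lambda$ is $\pm1/5$ modulo $1$, and the other is $\pm2/5$. So (2.2) and (2.3) identify the remaining term with $\xi$. ∎

Let $n$ tend to infinity through multiples of $100$ for which $0.6n+1$ is prime. Dirichlet's theorem provides infinitely many such $n$. Put
$$K=\tfrac14,\qquad \mathcal B_0=\{0.18,\,0.14,\,0.11,\,0.08\},\qquad \mathcal B_1=\{0.10,\,0.09,\,0.06,\,0.04\},$$
$$W(t)=\frac{\prod_{b\in\mathcal B_0}(t-bn)_{2bn}\ \prod_{b\in\mathcal B_1}(t-bn+\frac12)_{2bn}}{\prod_{\lambda\in\Lambda,\ |\lambda|<Kn}(t-\lambda)} .$$
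From now on, "zero" and "pole" refer to $W$. Counted with multiplicity, there are $1.02n$ zeros in $\mathbb Z$, $0.58n$ zeros in $\frac12+\mathbb Z$, and $2n$ poles. If $w_\alpha$ is the order of $W$ at $\alpha$, then
$$\deg W=-0.4n,\qquad \sum_\alpha w_\alpha^2=2n+2n\sum_{i=0,1}\ \sum_{b,b'\in\mathcal B_i}\min(b,b')=7.32n. \tag{3.2}$$

**Definition 3.2.** Put $N=2n+6$ and $L=N+\frac12\deg W=1.8n+6$. Define the rational numbers
$$H=\det\big(\varphi(t^{i+j}W)\big)_{0\le i,j<N},\qquad \Delta=\prod_{\alpha\ne\beta}(\alpha-\beta)^{w_\alpha w_\beta},$$
where the product runs over ordered pairs. Set
$$\theta_\infty=\log|H|+\tfrac14\log|\Delta|,\qquad \theta_\ell=v_\ell(H)+\tfrac14v_\ell(\Delta).$$

If $H\neq0$, the product formula reads
$$\theta_\infty=\sum_\ell\theta_\ell\log\ell. \tag{3.3}$$

## 4. Large primes and non-vanishing

In this section $\ell>0.6n$ and $\mathcal O=\mathbb Z_{(\ell)}$. As $n$ is large, $\xi\in\mathcal O$.

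### 4.1. Poles in a residue class

A class $c$ modulo $\ell$ contains exactly one $\sigma\in\Sigma\cap[0,\ell/2)$. It also contains $\sigma'=\sigma-\ell/2$. Call a pole in $c$ *inner* if it lies between $\sigma'$ and $\sigma$, and *outer* otherwise. The set $\Sigma(\lambda)$ contains no element of $c$ if $\lambda$ is inner, and exactly one if $\lambda$ is outer. Two distinct elements of $\frac1{10}\mathbb Z\cap(-Kn,Kn)$ in the same class have a difference of valuation exactly $1$. By Lemma 3.1,
$$v_\ell(F(\lambda))\ge0\quad(\lambda\text{ inner}),\qquad v_\ell(F(\lambda))=-5\quad(\lambda\text{ outer}). \tag{4.1}$$

Exactly one of $\sigma,\sigma'$ is an integer. Let $x_0$ be its absolute value, and let $x_1=\ell/2-x_0$ be the absolute value of the other. Put
$$\mathcal A_0=\{0.2,\,0.4\},\qquad \mathcal A_1=\{0.1,\,0.3\}.$$
The elements of $\Lambda$ in $c$ are obtained by adding $\ell\Lambda$ to that integer. So there are two candidates for an inner pole, with absolute values
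$$|x_0-0.2\ell|=|x_1-0.3\ell|\quad\text{and}\quad|x_0-0.4\ell|=|x_1-0.1\ell|. \tag{4.2}$$
There are four candidates for an outer pole, with absolute values
$$x_i+a\ell\qquad(i=0,1,\ a\in\mathcal A_i). \tag{4.3}$$
A candidate is a pole exactly when its absolute value is less than $Kn$.

Let $j_c$, $k_c$, $e_c$ be the numbers of inner poles, outer poles and zeros in $c$, counted with multiplicity. Then
$$k_c\le j_c\le2,\qquad e_c\le4. \tag{4.4}$$
Indeed, an outer pole of absolute value $x_i+a\ell$ forces an inner pole of absolute value $|x_i-a\ell|$. Two outer poles forcing the same inner pole would have absolute values with sum $\ell>2Kn$, which is impossible. Also $x_0+x_1>0.3n$, so at most one of $\sigma,\sigma'$ is a zero.

Let $\Pi_0$ and $\Pi_1$ be the monic polynomials whose roots are all the inner poles and all the outer poles, respectively.

**Lemma 4.1.** *Let $Q\in\mathcal O[t]$, and let $E$ be the polynomial part of $Q/\Pi_0$. Then $\varphi(Q/\Pi_0)-\varphi(E)\in\mathcal O$. Moreover, $v_\ell(\varphi(Q/\Pi_0))$ is*

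1. *always at least $-1$;*
2. *at least $0$ if $\deg E<4\ell-1$;*
3. *equal to $-1$ if $E$ is monic of degree $4\ell-1$.*

*Proof.* The polynomial $P(t)=-4B_{\ell-5}(t)/(\ell-5)$ lies in $\mathcal O[t]$. It satisfies $P(1-a)=P(a)$, and $P(a+1)\equiv P(a)-4a^{-5}\pmod\ell$ for units $a$. For an inner pole $\lambda$, the shifts in the proof of Lemma 3.1 involve only units. Repeating that proof with $P$ in place of $J_5$ gives
$$F(\lambda)-\xi\equiv8\big(P(-\lambda)+P(-2\lambda)-P(1/5)-P(2/5)\big)\pmod\ell .$$
Hence $F(\lambda)\equiv F(\lambda')$ for inner poles $\lambda\ne\lambda'$ in the same class, and
$$\varphi\Big(\frac1{(t-\lambda)(t-\lambda')}\Big)=\frac{F(\lambda)-F(\lambda')}{\lambda-\lambda'}\in\mathcal O .$$
Factors of $\Pi_0$ belonging to different classes are coprime modulo $\ell$. So $Q/\Pi_0-E$ is an $\mathcal O$-linear combination of such fractions and of fractions $1/(t-\lambda)$ with $\lambda$ inner. This proves the first assertion.

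By the von Staudt–Clausen theorem, $B_{j-3}$ lies in $\mathcal O$ unless $j-3=i(\ell-1)$ with $i\ge1$, in which case its valuation is $-1$. For $i\le3$, the factor $j(j-1)(j-2)$ in (3.1) is divisible by $\ell$. For $i=4$, all factors other than $B_{j-3}$ are units. Assertions 1–3 follow. ∎

### 4.2. A key proposition

**Proposition 4.2.** *We have $H\neq0$. For every prime $\ell>0.6n$,*
$$v_\ell(H)\ge-\sum_ck_c(5+j_c-e_c)-(2L-4\ell)_+ .$$

*Proof.* Let $k=\deg\Pi_1$. By (4.4), $k\le n$. Consider the basis of $\mathbb Q[t]_{<N}$ formed by
$$f_\lambda=\frac{\Pi_1}{t-\lambda}\quad(\lambda\text{ outer}),\qquad g_i=t^i\,\Pi_1\quad(0\le i<N-k).$$
Up to sign, its determinant in the monomial basis is the Vandermonde determinant of the outer poles. If $\mathcal M$ is the matrix of $(f,g)\mapsto\varphi(fgW)$ in this basis, then
$$v_\ell(H)=v_\ell(\det\mathcal M)-\sum_ck_c(k_c-1). \tag{4.5}$$

Lemma 4.1 applies to every entry of $\mathcal M$ except the diagonal entries $d_\lambda=\varphi(f_\lambda^2W)$. To treat these, let $\lambda\in c$ be outer, and let $r$ be the residue of $f_\lambda^2W$ at $\lambda$. By (4.4),
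$$v_\ell(r)=e_c+k_c-1-j_c\le3 .$$
We have $f_\lambda^2W=r/(t-\lambda)+Q/\Pi_0$, where the coefficients of $Q$ have valuation at least $\min(0,v_\ell(r))$. Since $\min(0,v_\ell(r))-1>v_\ell(r)-5$, Lemma 4.1 and (4.1) give
$$v_\ell(d_\lambda)=e_c+k_c-j_c-6\le-2 .$$

The entry $\varphi(g_ig_{i'}W)$ is integral if $i+i'<D:=4\ell-1-2k-\deg W$. Call $i$ *high* if $i+N-k-1\ge D$. There are at most $(2L-4\ell)_+$ high indices. Give $f_\lambda$ the weight $v_\ell(d_\lambda)/2$. Give $g_i$ the weight $-1/2$ if $i$ is high, and $0$ otherwise. The valuation of each entry is at least the sum of the weights of its row and column. Therefore
$$v_\ell(\det\mathcal M)\ge\sum_\lambda v_\ell(d_\lambda)-(2L-4\ell)_+ ,$$
and (4.5) gives the stated bound.

Now take $\ell=0.6n+1$. The numbers (4.2) are at most $0.4\ell<Kn$, so $j_c=2$ for every $c$. Hence $k=2n-2\ell$ and
$$D=1.2n+7=N-k-1 .$$
All indices are high. Divide each row and each column by $\ell$ raised to its weight, and reduce modulo $\sqrt\ell$. The $f$-block becomes diagonal and invertible, and the mixed blocks vanish. By Lemma 4.1, the $g$-block vanishes above its antidiagonal and has non-zero entries on it. Thus $\det\mathcal M\ne0$. ∎

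## 5. Estimates

### 5.1. The primes $\ell\le0.6n$

Put $m=\lfloor\log(5n)/\log\ell\rfloor$. For $c\in\Sigma$, let $V_c(R)$ be the $\ell$-adic Gauss valuation of $R(c+\ell^mt)$. Thus $V_c(t-\alpha)=\min(m,v_\ell(c-\alpha))$. Non-zero differences of elements of $\frac1{10}\mathbb Z\cap(-Kn,Kn)$ have valuation at most $m$.

**Lemma 5.1.** *Let $R=QW$ with $Q\in\mathbb Q[t]$ and $\deg Q\le2N-2$. Then*
$$v_\ell(\varphi(R))\ge\min_{c\in\Sigma}V_c(R)-4m-\varepsilon_\ell ,$$
*where $\varepsilon_\ell$ is independent of $n$ and vanishes for all but finitely many $\ell$.*

*Proof.* Let $u=\min_cV_c(R)$. If $\ell=5$, each $R(c+5^mt)$ is a power series converging on $\mathbb Z_5$, with coefficients of valuation at least $u$. The three derivatives cost $3m$, the last formula of (2.1) costs $m$, and $v_5(B_j)\ge-1$.

Let $\ell\neq5$, and write $R=E+\sum_\lambda r_\lambda/(t-\lambda)$ with $E$ a polynomial. Let $\Pi$ be the denominator of $W$. Given a pole $\lambda$, choose an integer $c\equiv\lambda\pmod{\ell^m}$. Then $V_c(\Pi)=m+v_\ell(\Pi'(\lambda))$, so $v_\ell(r_\lambda)\ge u+m$. Lemma 3.1 gives
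$$v_\ell(r_\lambda F(\lambda))\ge u-4m-\varepsilon_\ell .$$

Each partial fraction has $V_c\ge u$ for all $c$, so the same holds for $E$. Hence $E(t)$ and $E(t/2)$ are linear combinations of the polynomials $\binom tk$, $k<5n$, with coefficients of valuation at least $u$. The Volkenborn integral of the third derivative of $\binom tk$ is the coefficient of $z^{k+1}$ in $\log^4(1+z)$. Its valuation is at least $-4m$. ∎

Consequently, if $P_i$ is any monic rational polynomial of degree $i$ for each $i<N$, then
$$v_\ell(H)\ge\sum_{i<N}\min_{c\in\Sigma}V_c(P_i^2W)-N(4m+\varepsilon_\ell). \tag{5.1}$$

We also need an elementary count. Let $X$ consist of $O(n)$ consecutive terms of a progression with difference $1$, and suppose that $c-X\subset\mathbb Z_\ell$. Counting multiples of $\ell,\dots,\ell^m$ gives
$$\sum_{\alpha\in X}\min(m,v_\ell(c-\alpha))=\frac{|X|}{\ell-1}+O(m). \tag{5.2}$$
In our applications the inclusion can fail only for $\ell=2$ or $5$, and then every term equals $-1$. This count evaluates $V_c(W)$. It also evaluates the inner sums in
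$$v_\ell(\Delta)=\sum_\alpha w_\alpha\sum_{\beta\neq\alpha}w_\beta\,v_\ell(\alpha-\beta).$$

**Lemma 5.2.** *The following estimates hold.*

1. $\theta_5\ge6.8725\,n^2-O(n\log n)$.
2. $\theta_2\ge-O(n\log n)$.
3. $\theta_\ell\ge L^2/(\ell-1)-O(nm)$ *for* $\ell\le\sqrt{5n}$, $\ell\neq2,5$.
4. $\theta_\ell\ge L^2/\ell-11.83n-30$ *for* $\sqrt{5n}<\ell\le0.6n$.

*Proof.* In parts 1–3 we omit errors $O(m)$ in single sums and $O(nm)$ in double sums.

1. Take $P_i=(t)_i$. Then $V_c(P_i^2W)=i/2+0.4n+2n$, so $v_5(H)\ge5.8n^2$. The inner sum in $v_5(\Delta)$ is $2.4n$ when $\alpha$ is a zero. When $\alpha$ is a pole, it is $-1.6n-0.125n+1.5n=-0.225n$. So $v_5(\Delta)=3.84n^2+0.45n^2=4.29n^2$.

2. We have $V_c(W)=-1.56n$ for $c\in\mathbb Z$, and $V_c(W)=1.56n$ for $c\in\frac12+\mathbb Z$. Let the roots of $P_i$ be the first $i$ terms of the following sequence: first $0,1,\dots,0.78n-1$, then alternately the next unused positive half-integer and the next unused positive integer. Then $\min_cV_c(P_i^2W)=-(1.56n-2i)_+$, and so $v_2(H)\ge-(0.78n)^2$. On the other hand,
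$$v_2(\Delta)=(-0.98n)(-1.56n)+(0.58n)(1.56n)=4(0.78n)^2 .$$

3. With $P_i=(t)_i$, we get $v_\ell(H)\ge(N^2+N\deg W)/(\ell-1)$ and $v_\ell(\Delta)=(\deg W)^2/(\ell-1)$.

4. Here $m=1$ and $\varepsilon_\ell=0$. For $c$ modulo $\ell$, put $w(c)=V_c(W)=\sum_{\alpha\equiv c}w_\alpha$. Define the $P_i$ greedily, as in Bhargava's orderings: $P_0=1$ and $P_{i+1}=(t-c)P_i$, where the integer $c$ minimizes $V_c(P_i^2W)$. If the class $c$ is chosen $n_c$ times in $N$ steps, then (5.1) gives
$$v_\ell(H)\ge\sum_c\big(n_c(n_c-1)+n_cw(c)\big)-4N .$$
Also $v_\ell(\Delta)=\sum_cw(c)^2-\sum_\alpha w_\alpha^2$. Hence
$$\theta_\ell\ge\sum_c\Big(n_c+\frac{w(c)}2\Big)^2-5N-\frac14\sum_\alpha w_\alpha^2 .$$
Since $\sum_c(n_c+w(c)/2)=L$, the Cauchy–Schwarz inequality and (3.2) finish the proof. ∎

The prime number theorem gives $\sum_{\ell\le x}\log\ell\sim x$ and $\sum_{\ell\le x}\frac{\log\ell}{\ell-1}=\log x-\gamma+o(1)$. In the second sum, the terms $\ell=2,5$ must be replaced by parts 1 and 2 of the lemma. Using $L^2=3.24n^2+O(n)$, we obtain the following bound.

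**Proposition 5.3.** *We have*
$$\sum_{\ell\le0.6n}\theta_\ell\log\ell\ge3.24\,n^2\log n-(C+o(1))\,n^2,$$
*where*
$$C=7.098+3.24\Big(\gamma+\log\frac{10}3\Big)-6.0625\log5<3.112 .$$

### 5.2. The primes $\ell>0.6n$

**Proposition 5.4.** *For large $n$, we have $\sum_{\ell>0.6n}\theta_\ell\log\ell\ge-3.216\,n^2$.*

*Proof.* In the notation of Section 4,
$$v_\ell(\Delta)=\sum_c(j_c+k_c)(j_c+k_c-1-2e_c).$$
So Proposition 4.2 gives
$$-\theta_\ell\le7S_1-S_2-\tfrac12S_3+\tfrac12S_4+(2L-4\ell)_+ ,$$
where
$$S_1=\sum_ck_c,\qquad S_2=\sum_ck_c(2-j_c),\qquad S_3=\sum_c\binom{j_c+k_c}2,\qquad S_4=\sum_ce_c(j_c-k_c).$$
All these terms vanish for $\ell>5n$.

Put $y=\ell/n$. Each integer in $(0,\ell/2)$ occurs as $x_0$ for exactly two classes. Up to errors $O(1/n)$, (4.2) and (4.3) give
$$\frac{S_1}n=2\sum_{a\in\mathcal A_0\cup\mathcal A_1}(K-ay)_+ ,$$
$$\frac{S_2}n\ge2\min(K-0.2y,\,0.4y-K)_++2\min(K-0.1y,\,0.3y-K)_+ ,$$
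$$\frac{S_4}n\le2\sum_{i=0,1}\ \sum_{a\in\mathcal A_i}\ \sum_{b\in\mathcal B_i}\big[(K+b-ay)_+-2(K-ay)_++(K-b-ay)_+\big].$$
For $S_2$ we counted the outer poles of absolute value $x_0+0.2\ell$ or $x_1+0.1\ell$ whose class lacks its second inner pole. For $S_4$, the factor of $W$ indexed by $b\in\mathcal B_i$ contributes one zero to each class with $x_i<bn$. In those classes we counted all inner poles, but only the outer poles (4.3) with the same $i$.

Two poles in one class differ by $i\ell/5$ with $1\le i\le4$. For each $i$ there are $3(2Kn-i\ell/5)_++O(1)$ such pairs. Hence $S_3=3S_1+O(1)$.

By the prime number theorem, it remains to integrate over $y\ge0.6$. We use
$$\int_{0.6}^\infty2(u-ay)_+\,dy=\frac{(u-0.6a)_+^2}a .$$
The contributions of the four values of $a$ are as follows.

| $a$ | $0.1$ | $0.2$ | $0.3$ | $0.4$ | total |
|---|---|---|---|---|---|
| $S_1/n$ | $0.361$ | $0.0845$ | $0.049/3$ | $0.00025$ | $<0.462084$ |
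| bound for $S_4/n$ | $0.466$ | $0.692$ | $0.151$ | $0.20075$ | $1.50975$ |

The bound for $S_2/n$ consists of two triangles, of total area $\frac56K^2+\frac{10}3K^2=\frac{25}{96}$. The function $(3.6-4y)_+$ has integral $0.18$. The total is at most
$$5.5\cdot0.462084-\frac{25}{96}+\frac{1.50975}2+0.18<3.216 .\qquad∎$$

### 5.3. A comparison measure

Put $M=0.9$. For $2K<s\le M$, the set
$$E_s=\{iy:\ y\in\mathbb R,\ K^2+y^2\le s|y|\}$$
is the inverse image under $z\mapsto z^2$ of an interval of length $s\sqrt{s^2-4K^2}$. Let $\tau_s$ be the symmetric measure of mass $2$ on $E_s$ obtained by lifting the arcsine distribution of that interval. The classical formula for the arcsine potential gives
$$U^{\tau_s}=\log\frac{s\sqrt{s^2-4K^2}}4\quad\text{on }E_s .$$
Off $E_s$, the potential is locally the real part of a primitive of $2z/\sqrt{(z^2-K^2)^2+s^2z^2}$, where the root is asymptotic to $z^2$.

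Define
$$\nu=2\,du|_{[-K,K]}+\int_{2K}^M\tau_s\,ds,\qquad \Psi(z)=2U^\nu(z)-2\pi|\operatorname{Im}z|,\qquad\psi=\Psi-\Psi(iK).$$
Such superpositions go back to Buyarov and Rakhmanov [BR]; this one is modelled on the zeros of Wilson polynomials. The measure $\nu$ has mass $1.8$ and bounded density on finitely many segments. The function $\psi$ is even.

**Lemma 5.5.**

1. *On the imaginary axis $\psi\le0$, with equality on $E_M$.*
2. *On $[0,K]$ the function $\psi$ is increasing. Moreover,*
$$\psi(u)\ge21.6\,(u^2-0.12^2)\quad(0\le u\le0.12),\qquad\psi(u)\le28.8\,(u^2-0.098^2)\quad(0\le u\le0.18).$$
3. *The number $\mathcal E=I(\nu)-2\pi\int|\operatorname{Im}z|\,d\nu$ satisfies $\mathcal E<-6.417$.*

*Proof.* 1. Let $y>0$ and $r=y/(K^2+y^2)$. The derivative of $U^{\tau_s}(iy)$ is $0$ if $sr>1$. If $sr<1$, it is $\pm2r/\sqrt{1-s^2r^2}$, with the sign of $y-K$. Integration in $s$ gives
$$\frac{d}{dy}\psi(iy)=8\arctan\frac Ky-2\pi\pm4\big(\arcsin\min(1,Mr)-\arcsin2Kr\big)=\mp4\arccos\min(1,Mr).$$
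This proves part 1.

2. The same formula gives $\psi(0)=-4\int_0^\alpha\arccos(Mr)\,dy$, where $\alpha=(0.9-\sqrt{0.56})/2<0.076$. On $[0,\alpha]$ we have $y/\alpha\le Mr\le My/K^2$. Since $\int_0^1\arccos u\,du=1$, it follows that
$$-0.304<-4\alpha\le\psi(0)\le-4K^2/M<-0.277 .$$
For $0<u<K$,
$$\psi'(u)=4\log\frac{K+u}{K-u}+\int_{2K}^M\frac{4u\,ds}{\sqrt{(K^2-u^2)^2+s^2u^2}}=4\operatorname{arsinh}\frac{14.4u}{1-16u^2}>0 .$$
For $u\le0.12$, concavity and $\operatorname{arsinh}1.728>1.296$ give $\psi'(u)\ge43.2u$. For $u\le0.18$, we have $(1+34.56u^2)(1-16u^2)\ge1$. Together with $\sinh v\ge v+v^3/6$, this gives $\psi'(u)\le57.6u$. Integrating proves part 2.

3. Regard $M\ge2K$ as a variable. Since $\Psi$ is constant on $E_M$,
$$\mathcal E'(M)=\int\Psi\,d\tau_M=2\Psi(iK),\qquad\mathcal E''(M)=4\log\frac{M\sqrt{M^2-4K^2}}4 .$$
Put $G(u)=u^2(\log u-\frac32)$. Direct integration gives $\mathcal E(2K)=4G(2K)$ and $\mathcal E'(2K)=8K\log(2K^2)-16K$. Therefore
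$$\mathcal E=G(M-2K)+6G(M)+G(M+2K)-G(2M)-2G(2K).$$
For our parameters, this equals
$$0.16\log0.4+4.86\log0.9+1.96\log1.4-3.24\log1.8+0.5\log2-4.86=-6.41702\ldots\qquad∎$$

### 5.4. The archimedean absolute value

**Proposition 5.6.** *For large $n$, we have $\theta_\infty\le3.24\,n^2\log n-6.358\,n^2$.*

*Proof.* **An integral representation.** For $0<c<1$, we have the classical formula
$$B_j=\frac1{2\pi i}\int_{\operatorname{Re}t=-c}\frac{\pi^2t^j}{\sin^2\pi t}\,dt .$$
Let $\Gamma$ be the line $\operatorname{Re}t=-1/10$. Three integrations by parts show that $\varphi(Q)=\int_\Gamma Q\,g\,dt$ for polynomials $Q$, where
$$g(t)=\frac1{24\pi i}\Big(\frac{16\pi^2}{\sin^2\pi t}+\frac{2\pi^2}{\sin^22\pi t}\Big)'''=O\big(e^{-2\pi|\operatorname{Im}t|}\big).$$
The numbers $c_\lambda=F(\lambda)-\int_\Gamma g(t)\,dt/(t-\lambda)$ are bounded. By partial fractions, for every polynomial $Q$,
$$\varphi(QW)=\int_\Gamma QWg\,dt+\sum_\lambda c_\lambda Q(\lambda)\operatorname{Res}_\lambda W=:\int Q\,d\mu .$$
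Andréief's identity then gives
$$|H|\le\frac1{N!}\int\prod_{i\neq j}|t_i-t_j|\ \prod_{i=1}^Nd|\mu|(t_i). \tag{5.3}$$

**The weight.** Let $\mathcal B=\mathcal B_0\cup\mathcal B_1$ and $e(u)=\#\{b\in\mathcal B:|u|\le b\}$. Let $\eta$ be the signed measure $(e(u)-4)\,du$ on $[-K,K]$; its mass is $-0.4$. Comparing sums over progressions with integrals, we find
$$\log|W(t)|=-0.4n\log n+nU^\eta(t/n)+O(\log(n+|t|))\qquad(t\in\Gamma).$$
The same estimate holds for $\log|\operatorname{Res}_tW|$ at a pole $t$. Similarly,
$$\log|\Delta|=0.16n^2\log n+n^2I(\eta)+O(n\log n). \tag{5.4}$$

**The Vandermonde factor.** Put $z_i=t_i/n$. Let $\rho_n$ be $1/n$ times the sum of the uniform probability measures on the circles of radius $1/n$ centred at the $z_i$. By subharmonicity,
$$\sum_{i\ne j}\log|z_i-z_j|\le n^2I(\rho_n)+N\log n .$$
The signed measure $\rho=\nu-\eta/2$ has mass $2$, so $I(\rho_n-\frac N{2n}\rho)\le0$. Its potential is uniformly continuous on $\mathbb C$ and has logarithmic growth. Expanding the last inequality gives, uniformly in the $z_i$,
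$$\sum_{i\ne j}\log|z_i-z_j|\le-n^2I(\rho)+\sum_i\Big(2nU^\rho(z_i)+O(\log(2+|z_i|))\Big)+o(n^2).$$

**Integration.** We have $2U^\rho+U^\eta=2U^\nu$. After extracting powers of $n$ and the errors above, each variable in (5.3) therefore carries the factor $e^{n\Psi(iK)}e^{n\psi(z_i)}$.

By Lemma 5.5(1), and since $\psi(iy)\sim-2\pi|y|$, the integral over $\Gamma$ of the second factor with its error term is at most $e^{o(n)}$. Each pole is occupied by at most one variable, since otherwise the integrand in (5.3) vanishes. So the poles contribute at most
$$e^{o(n^2)}\prod_\lambda\big(1+e^{n\psi(\lambda/n)}\big)=\exp\Big(4n^2\int_{-K}^K\psi_+\,du+o(n^2)\Big).$$
We obtain
$$\log|H|\le3.2n^2\log n+n^2\Big(2\Psi(iK)-I(\rho)+4\int_{-K}^K\psi_+\,du+o(1)\Big).$$

The definitions and Lemma 5.5(1) give the two identities
$$\tfrac14I(\eta)-I(\rho)=-I(\nu)-0.2\,\Psi(iK)+\tfrac12\int\psi\,d\eta,\qquad \mathcal E=-I(\nu)+1.8\,\Psi(iK)+2\int_{-K}^K\psi\,du .$$
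With (5.4), they yield
$$\theta_\infty\le3.24n^2\log n+(\mathcal E+\delta+o(1))\,n^2,$$
where
$$\delta=\int_{-K}^K\Big(\frac e2\,\psi_++\Big(4-\frac e2\Big)\psi_-\Big)du=\sum_{b\in\mathcal B}\Big(\int_0^b\psi_+\,du+\int_b^K\psi_-\,du\Big).$$
By Lemma 5.5(2),
$$\delta\le9.6\sum_{b\in\mathcal B}(b-0.098)_+^2(b+0.196)+7.2\sum_{b\in\mathcal B}(0.12-b)_+^2(b+0.24)<0.0305+0.0278 .$$
Hence $\mathcal E+\delta<-6.358$. ∎

## 6. Proof of the main theorem

Suppose that $\zeta_5(5)$ is rational. By Lemma 3.1 and Proposition 4.2, $H$ is a non-zero rational number for infinitely many $n$. For large such $n$, Propositions 5.3, 5.4 and 5.6 give
$$\theta_\infty-\sum_\ell\theta_\ell\log\ell\le(-6.358+3.112+3.216)\,n^2=-0.03\,n^2 .$$
This contradicts (3.3), and Theorem 1.1 is proved. ∎

## 7. Linear independence of Hurwitz values

We now prove Theorem 1.2. By (2.2), we may assume that $0<x<1$. Suppose that
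$$\xi=c_3J_3(x)+c_5J_5(x)\in\mathbb Q$$
for integers $c_3,c_5$, not both zero. Beukers [B, Theorem 11.2] proved that $J_3(x)$ is irrational whenever the denominator of $x$ is a power of $p$ greater than $2$. So $c_5\ne0$.

Take $\Sigma=\mathbb Z$ and $\Lambda=\pm x+\mathbb Z$, and let $n$ be a large prime. Define $H$ as before, with
$$\varphi(R)=-\int_{\mathbb Z_p}\Big(c_3R'+\frac{c_5}6R'''\Big)dt,\qquad W=\prod_{\lambda\in\Lambda,\ |\lambda|<n}\frac1{t-\lambda},\qquad N=6n .$$
There are $4n$ poles. By (2.2),
$$F(\lambda)=\xi-\sum_{\sigma\in\Sigma(\lambda)}\Big(\frac{2c_3}{|\sigma-\lambda|^3}+\frac{4c_5}{|\sigma-\lambda|^5}\Big),$$
so $H$ is rational. We do not need $\Delta$ here.

**Primes $\ell\ge n$.** If $\sigma\in[0,\ell)$ is an integer, call a pole in its class inner when it lies between $\sigma-\ell$ and $\sigma$. Then (4.1) holds and $j_c,k_c\le2$. The first assertion of Lemma 4.1 holds with the same proof, using both $B_{\ell-3}(t)$ and $B_{\ell-5}(t)$. The moments $\varphi(t^j)$ have valuation at least $-1$, and they are integral for $j<2\ell-1$. With this threshold, the proof of the bound in Proposition 4.2 gives
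$$-v_\ell(H)\le7S_1-S_2+(8n-2\ell)_+ .$$

Let $b\in(0,\frac12)\cap\frac1q\mathbb Z$ satisfy $b\ell\in\Lambda$. The positive outer poles have the form $\sigma+b\ell$ or $\sigma+(1-b)\ell$. The inner candidates are $\sigma-b\ell$ and $\sigma-(1-b)\ell$. By symmetry, with $y=\ell/n$ and up to $O(1/n)$,
$$\frac{S_1}n=2(1-by)_++2(1-(1-b)y)_+,\qquad\frac{S_2}n\ge2\min(1-by,\,(1-b)y-1)_+ .$$
Put $\beta=1/b+1/(1-b)$. Over $y\ge1$, these two expressions have integrals $\beta-3$ and $\beta-4$, while $(8-2y)_+$ has integral $9$. The prime number theorem in progressions gives
$$\sum_{\ell\ge n}v_\ell(H)\log\ell\ge-(6\bar\beta-8+o(1))\,n^2,\qquad\bar\beta=\frac{2p}{p-1}\sum_{1\le j<q,\ p\nmid j}\frac1j. \tag{7.1}$$

**Non-vanishing.** Take $\ell=n$. Every class has two inner and two outer poles, so $\Pi_1\equiv\Pi_0\pmod\ell$ and $N-k=4\ell$. Rescale $\mathcal M$ as in Proposition 4.2, giving every $g_i$ the weight $-1/2$. After reduction, the $f$-block is again diagonal and invertible, and the mixed blocks vanish.

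We have $\ell B_j\equiv\sum_{c\in\mathbb F_\ell}c^j\pmod\ell$. So the reduced $g$-block is the matrix of the form
$$(f,g)\longmapsto-\sum_{c\in\mathbb F_\ell}\Big(c_3(fg)'(c)+\frac{c_5}6(fg)'''(c)\Big)$$
on $\mathbb F_\ell[t]_{<4\ell}\cong\prod_c\mathbb F_\ell[t]/(t-c)^4$. On each factor the form is antitriangular, with antidiagonal entries $-c_5\ne0$. Thus $H\ne0$.

**Primes $\ell<n$.** Lemma 5.1, (5.1) and (5.2) hold with $2qn$ in place of $5n$, and with $p$ in the role of $5$. Taking $P_i=(t)_i$ gives
$$v_p(H)\ge\Big(\frac{36}{p-1}+24r\Big)n^2-O(n\log n),\qquad v_\ell(H)\ge\frac{12n^2}{\ell-1}-O(nm)\quad(\ell\ne p).$$
For $\ell>\sqrt{2qn}$ we use the greedy basis instead. In each of the two progressions, the number of poles in a class has variance at most $1/4$. So $\sum_cw(c)^2\le16n^2/\ell+\ell$, and
$$v_\ell(H)\ge\sum_c\Big(n_c+\frac{w(c)}2\Big)^2-\frac14\sum_cw(c)^2-5N\ge\frac{12n^2}\ell-\frac\ell4-30n .$$
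Put $h=\log q+\frac{\log p}{p-1}$. Summation gives
$$\sum_{\ell<n}v_\ell(H)\log\ell\ge12n^2\log n+(24h-12\gamma-30.125+o(1))\,n^2. \tag{7.2}$$

**The archimedean place.** We repeat the proof of Proposition 5.6 on the line $\operatorname{Re}t=-1/(2q)$, with
$$\eta=-2\,du|_{[-1,1]},\qquad\nu=du|_{[-1,1]}+\int_1^M\tau_s\,ds,\qquad M=2 .$$
Here $\tau_s$ is twice the arcsine distribution on $i[-\sqrt{s^2-1},\sqrt{s^2-1}]$, and $\psi=\Psi-\Psi(0)$. For $y>0$,
$$\frac d{dy}\psi(iy)=-4\arccos\min\Big(1,\frac M{\sqrt{1+y^2}}\Big).$$
So $\psi\le0$ on the imaginary axis, with equality on the supports of the $\tau_s$. On $[0,1]$ both parts of $U^\nu$ increase, so $\psi\ge0$ there. The correction term $\delta=2\int_{-1}^1\psi_-\,du$ therefore vanishes.

As in Lemma 5.5, we have $\mathcal E(1)=\frac14I(\eta)$, $\mathcal E'(1)=-8$ and $\mathcal E''(M)=4\log\frac{M^2-1}4$. Hence
$$\log|H|\le12n^2\log n+\big(\mathcal E(2)-\mathcal E(1)+o(1)\big)n^2,\qquad\mathcal E(2)-\mathcal E(1)=18\log3-20\log2-18. \tag{7.3}$$

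**Conclusion.** The product formula and (7.1)–(7.3) force
$$24h<16.964+6\bar\beta .$$
This fails for $q=4,5,7$:

| $q$ | $4$ | $5$ | $7$ |
|---|---|---|---|
| $16.964+6\bar\beta$ | $48.964$ | $48.214$ | $51.264$ |
| $24h$ | $>49.90$ | $>48.28$ | $>54.48$ |

In general,
$$\sum_{j<q,\ p\nmid j}\frac1j=\Big(1-\frac1p\Big)\sum_{j\le q}\frac1j+\frac1p\sum_{q/p<j\le q}\frac1j ,$$
so $\bar\beta\le2(1+h)$. The forced inequality would then give $h<2.42$. But $h>2.5$ for every prime power $q\ge8$. This proves Theorem 1.2. ∎

## References

[B] F. Beukers, *Irrationality of some $p$-adic $L$-values*, Acta Math. Sin. (Engl. Ser.) 24 (2008), 663–686.

[Br] F. Brown, *Mellin transforms, transfinite diameter and rational approximations of integrals*, arXiv:2604.20741.

[BR] V. S. Buyarov and E. A. Rakhmanov, *Families of equilibrium measures in an external field on the real axis*, Sb. Math. 190 (1999).

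[Cal] F. Calegari, *Irrationality of certain $p$-adic periods for small $p$*, Int. Math. Res. Not. (2005); arXiv:math/0408214.

[CDT] F. Calegari, V. Dimitrov and Y. Tang, *Arithmetic holonomy bounds and effective Diophantine approximation*, arXiv:2510.04156.

[Co] H. Cohen, *Number Theory, Volume II: Analytic and Modern Tools*, Springer, 2007.

[D] M. Davidson, *The irrationality of $\zeta(5)$ and finite windows of odd zeta values*, arXiv:2612.06858.

[F] A. Fauzan, *$\zeta(5)$ is irrational*, preprint (2026), doi:10.5281/zenodo.22826419.

[FSZ] S. Fischler, J. Sprang and W. Zudilin, *Many odd zeta values are irrational*, Compos. Math. 155 (2019), 938–952.

[KP] M. Kawashima and A. Poëls, *A linear independence criterion for $p$-adic Hurwitz zeta values at odd integers*, arXiv:2610.15525.

[L] L. Lai, *The linear independence of $1$, $\zeta(3)$, and $\zeta(4)$*, arXiv:2610.06838.

[LLS] L. Lai, C. Lupu and J. Sprang, *On the irrationality of certain $p$-adic zeta values*, arXiv:2505.23088.

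[LS] L. Lai and J. Sprang, *Many $p$-adic odd zeta values are irrational*, arXiv:2306.10393.

[LSZ] L. Lai, J. Sprang and W. Zudilin, *A note on the irrationality of $\zeta_2(5)$*, arXiv:2505.05005.

[S] J. Sprang, *Linear independence result for $p$-adic $L$-values*, Duke Math. J. 169 (2020).

[ST] E. B. Saff and V. Totik, *Logarithmic Potentials with External Fields*, Springer, 1997.

[Z] W. Zudilin, *A determinantal approach to irrationality*, Constr. Approx. 45 (2017).
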